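\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent{\bf Proof: }}

\begin{document}
\title[Boltzmann flow in a disordered medium]{Boltzmann flow through a disordered porous medium with diffusive boundary condition}
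\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a hard sphere gas in a porous solid whose walls reflect molecules diffusively. The pores are uniformly smooth and connected, and are otherwise arbitrary. Formal expansions in periodic media predict a nonlinear diffusion equation for the density, but without periodicity such expansions cannot be closed. We prove instead that the Boltzmann equation obeys a De Giorgi--Nash estimate at large scales. This gives global solutions for slowly varying densities of any amplitude. If the medium is stationary and ergodic, with no mixing assumption, we derive Darcy's law almost surely, both at a fixed Knudsen number and in a joint limit that leads to the porous medium equation. By means of Knudsen layers and the slip boundary condition, we also prove Klinkenberg's law for the permeability of the random medium.
\end{abstract}
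\maketitle

\section{Introduction}
\subsection{Problem settings}
This paper concerns a rarefied gas that fills the pores $\delta\Omega$ of a solid kept at unit temperature. Here $\Omega\subset\R^3$ is open and $\delta>0$ is the small pore size. Let $\vep\in(0,1]$ be the ratio of the mean free path to the pore size. On the time scale of filtration, the distribution function solves
\begin{equation}\label{B}
\frac{\delta}{\vep}\pa_tF+v\cdot\nabla_xF=\frac1{\vep\delta}Q(F,F),\qquad t>0,\ x\in\delta\Omega,\ v\in\R^3.
\end{equation}
The collision operator is that of hard spheres,
\[
Q(F_1,F_2)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)]\dd\omega\dd v_*,
\]
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. Let $n$ be the normal pointing into the solid, let $\gamma_\pm$ be the parts of the phase boundary where $n\cdot v\gtrless0$, and put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The walls reflect diffusively and the gas starts from rest:
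\begin{equation}\label{BC}
F|_{\gamma_-}=\sqrt{2\pi}\,\mu\int_{n\cdot v_*>0}F(v_*)(n\cdot v_*)\dd v_*,\qquad F|_{t=0}=\rho_0(x)\mu .
\end{equation}
We assume that, for some constant $\rho_\infty$,
\begin{equation}\label{data}
p_0:=\rho_0-\rho_\infty\in H^1\cap W^{1,\infty}(\R^3),\qquad \rho_-:=\inf\rho_0>0 .
\end{equation}
We write $\rho_+=\sup\rho_0$. The ratio $\rho_+/\rho_-$ is arbitrary.

Let $d$ be the signed distance to $\pa\Omega$, positive in $\Omega$. Fix $d_0\in(0,\frac16]$ and $M\geq1$. We write $\Omega\in\CG$ if the following conditions hold.
\begin{itemize}
\item[(G1)] On $\{|d|<6d_0\}$ the function $d$ is $C^8$, with norm at most $M$.
\item[(G2)] $|d|\le1$ on $\R^3$.
\item[(G3)] Any $y,y'\in\Omega$ are joined in $\Omega$ by a curve of length at most $M(1+|y-y'|)$.
\end{itemize}
A \emph{random medium} is a random set $\Omega$ that belongs to $\CG$ almost surely and is stationary under an ergodic measure preserving action of $\R^3$. An example is the complement of the balls of radius $\frac1{10}$ centered at a saturated random parking process with exclusion distance $\frac12$. For stationary fields we use the means
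\[
\M[g]=\E\int_{\Omega\cap[0,1)^3}g\dd y,\qquad \M_\pa[g]=\E\int_{\pa\Omega\cap[0,1)^3}g\dd S .
\]
The porosity is $\phi=\M[1]$. We denote by $L^2_{\rm pot}$ the space of stationary, square integrable, curl free fields on $\R^3$ with expectation zero.

\subsection{Darcy approximation}
We first describe the limit formally. Put
\[
\Gamma(f,g)=\frac{Q(\sm f,\sm g)+Q(\sm g,\sm f)}{2\sm},\qquad Lf=-2\Gamma(\sm,f),
\]
\[
P_\gamma f=\sqrt{2\pi\mu}\int_{n\cdot v>0}f\sm\,(n\cdot v)\dd v .
\]
Let $P$ be the orthogonal projection of $L^2_v$ onto $\ker L={\rm span}\{\sm,v\sm,|v|^2\sm\}$. For any $f$ we write
\[
f^\perp=(I-P)f,\quad a_f=\langle f,\sm\rangle,\quad b_f=\langle f,v\sm\rangle,\quad u_f=f-a_f\sm,
\]
and we drop the subscript when $f$ is understood.

The walls absorb momentum and energy, so only the density should survive as $\delta\to0$. Try $F\approx\rho\mu-\delta\vep^{-1}\rho\sm\,\chi(x/\delta,v)$ in a random medium, and put $\ka=\vep/\rho$ and $\xi=\nabla\rho$. This leads to the cell problem
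\begin{equation}\label{cell}
T_\ka\chi:=\ka^{-1}v\cdot\nabla_y\chi+\ka^{-2}L\chi=(\xi+\Phi)\cdot v\sm\ \text{ in }\Omega,\qquad \chi|_{\gamma_-}=P_\gamma\chi .
\end{equation}
The unknowns are a stationary function $\chi$ and a field $\Phi\in L^2_{\rm pot}$. The latter accounts for density fluctuations that are not stationary. The \emph{apparent permeability} is defined by $\KK(\ka)\xi=\M[b_\chi]$. Conservation of mass then predicts
\begin{equation}\label{lim}
\phi\,\pa_t\rho=\dv(A(\rho)\nabla\rho),\qquad\rho|_{t=0}=\rho_0,
\end{equation}
with $A(\rho)=\rho\KK(\vep/\rho)$. By a solution of \eqref{lim} we mean a continuous weak solution with $\rho_-\le\rho\le\rho_+$, $\rho-\rho_\infty\in L^\infty_tL^2_x$ and $\nabla\rho\in L^2_{t,x}$.

\subsection{Slip boundary condition}
For small $\ka$ we apply the Chapman--Enskog expansion to \eqref{cell}. Let
\[
\hat A=L^{-1}\big[(v\otimes v-\tfrac13|v|^2I)\sm\big],
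\]
and let $\iota=\langle\hat A_{12},v_1v_2\sm\rangle>0$ be the viscosity. For a divergence free field $U$ and a scalar $q$, set
\[
X[U,q]=U\cdot v\sm+\ka\big(q\sm-\hat A:\nabla U\big).
\]
The rotation invariance of $L$ gives
\begin{equation}\label{CE}
T_\ka X[U,q]=(\nabla q-\iota\Delta U)\cdot v\sm+E[U],\qquad E[U]=-\big(v\cdot\nabla(\hat A:\nabla U)\big)^\perp .
\end{equation}
So the leading velocity $W=W_\xi$ should solve the Stokes problem
\begin{equation}\label{St}
-\iota\Delta W+\nabla q=\xi+\Phi_0,\quad\dv W=0\ \text{ in }\Omega,\qquad W|_{\pa\Omega}=0,
\end{equation}
with $W,q$ stationary and $\Phi_0\in L^2_{\rm pot}$. Darcy's permeability is $\KK_0\xi=\M[W_\xi]$.

Put $N=\nabla d$. On the wall $\nabla W=N\otimes S_\xi$, where the shear $S_\xi=\pa_NW_\xi$ is tangential. Hence $X[W,q]$ violates the boundary condition at order $\ka$. As in \cite{Coron,DLYZ}, a decaying Knudsen layer removes this defect provided that the velocity slips by $\ka\zeta S_\xi$. The constant $\zeta>0$ comes from the Milne problem; see Lemma \ref{Kr}. The slip changes the mean flux by $\ka\KK_1\xi$, where
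\begin{equation}\label{K1}
\xi'\cdot\KK_1\xi=\iota\zeta\,\M_\pa[S_\xi\cdot S_{\xi'}].
\end{equation}

\subsection{Main result}
Let $w=(1+|v|^2)^2$, and let $\|f\|_\infty$ be the supremum of $w|f|$ over all variables. The first theorem involves no randomness and no periodicity.

\begin{theorem}\label{T1}
Assume \eqref{data}. There are $\alpha\in(0,\frac12)$, depending only on $d_0,M,\rho_\pm$, and $\delta_0,C>0$, depending also on $\rho_0$, with the following property. If $\Omega\in\CG$ and
\begin{equation}\label{reg}
0<\vep\le1,\qquad0<\delta\le\min\{\delta_0,\vep^{16/\alpha}\},
\end{equation}
then \eqref{B}--\eqref{BC} has a global solution $F\ge0$. Its density $\rho^\delta=\int F\dd v$ satisfies
\begin{gather}
\frac{\rho_-}2\le\rho^\delta\le2\rho_+,\quad\Big\|\frac{F-\rho^\delta\mu}{\sm}\Big\|_\infty\le C\delta^{\alpha/2},\quad\sup_t\Big\|\frac{F-\rho_\infty\mu}{\sm}\Big\|_{L^2_{x,v}}\le C,\label{m1}\\
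|\rho^\delta(t,x)-\rho^\delta(t',x')|\le C\big(|t-t'|^{\alpha/2}+|x-x'|^\alpha+\delta^{\alpha/2}\big),\label{m2}\\
|\rho^\delta(t,x)-\rho_\infty|\le C\big((1+t)^{-3/4}+\delta^{\alpha/2}\big).\label{m3}
\end{gather}
It is the only solution that satisfies \eqref{m1}.
\end{theorem}

\begin{theorem}\label{T2}
Let $\Omega$ be a random medium and let $\delta\to0$ subject to \eqref{reg}. Suppose that either
\begin{itemize}
\item[(i)] $\vep$ is fixed, and $A(\rho)=\rho\KK(\vep/\rho)$; or
\item[(ii)] $\vep\to0$, and $A(\rho)=\rho\KK_0$.
\end{itemize}
Then \eqref{lim} has a unique solution $\rho$, and almost surely, for every $R>0$,
\[
\sup_{t\ge0,\ x\in\delta\Omega,\ |x|\le R,\ v\in\R^3}\ \frac{w\,|F-\rho\mu|}{\sm}\longrightarrow0 .
\]
Moreover Darcy's law holds almost surely: with $F$ extended by zero to the solid,
\[
\frac\vep\delta\int_{\R^3}vF\dd v\rightharpoonup-A(\rho)\nabla\rho\quad\text{in }L^2((0,\infty)\times\R^3).
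\]
\end{theorem}

\begin{theorem}\label{T3}
In every random medium, $\KK_0$ and $\KK_1$ are symmetric and positive definite, and
\[
\KK(\ka)=\KK_0+\ka\KK_1+O(\ka^{8/7})\qquad\text{as }\ka\to0 .
\]
\end{theorem}

\begin{remark}
The pressure equals $\rho$, so the permeability in case (i) is approximately $\KK_0+\vep\KK_1/\rho$. This increase, inversely proportional to the pressure, is the law that Klinkenberg \cite{Kl} found in experiments.
\end{remark}

\begin{remark}
The exponent $\alpha$ comes from the De Giorgi--Nash theorem and is not explicit. Condition \eqref{reg} is stronger than smallness of the typical pore Reynolds number $\delta/\vep^2$. We obtain no rate in Theorem \ref{T2}, and we do not expect $8/7$ to be optimal. The class $\CG$ excludes Poisson obstacles, which may touch and which leave arbitrarily large voids.
\end{remark}

Darcy's law has mostly been derived from fluid equations. For Stokes flow this was done by Tartar \cite{Ta} in periodic media and by Beliaev and Kozlov \cite{BK} in random media. Masmoudi \cite{Ma} obtained the porous medium equation from the compressible Navier--Stokes system in a periodic medium; see \cite{GBNN} for recent work. If a slip condition is postulated, formal homogenization gives a Klinkenberg tensor \cite{SA}, which can be computed from the no-slip cell problem \cite{LZV}.

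The closest works at the kinetic level are those of Charrier and Dubroca \cite{CD} and of Taguchi and Charrier \cite{TC}. They derive diffusion models and cell problems in periodic media by formal expansions. Apparent permeabilities are computed numerically in \cite{Wu}. Rigorous diffusion limits are known for collisionless particles among periodic diffusive scatterers \cite{BDG}, and for BGK-type models without walls \cite{EMY}. For the Boltzmann equation with diffusive reflection, solutions close to a global Maxwellian and their fluid limits are constructed in bounded domains \cite{Guo,EGKM} and outside an obstacle \cite{DNZ}. We know of no earlier homogenization theorem for the nonlinear Boltzmann equation in a random porous medium.

Our starting point is the work of Duan, Liu, Yang and Zhang \cite{DLYZ} on heat transfer in a slab. Following Coron \cite{Coron}, they add Knudsen layers to a Chapman--Enskog expansion and read off the slip conditions. They then control the remainder around a local Maxwellian by an energy estimate, an improved estimate on the macroscopic part, and an $L^\infty$ estimate. We use their construction in the cell problem, and the same three steps for the evolution.

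The middle step needs a new argument. In a random medium $\chi$ is only known to be square integrable, and higher correctors are not available. So there is no expansion with a pointwise small remainder. We observe that every large scale limit of the linearized problem satisfies
\[
\theta\pa_tp+\dv j=0,\qquad |j|^2+|\nabla p|^2\le-C\,j\cdot\nabla p,
\]
whatever the geometry. Such a function $p$ is H\"older continuous, and the compactness method of Avellaneda and Lin \cite{AL} transfers this regularity to the kinetic equation. We also use the energy method of Murat and Tartar \cite{MT}, a space-time Poincar\'e inequality in the spirit of \cite{AAMN}, and Guo's $L^2$--$L^\infty$ argument \cite{Guo}.

Section \ref{s2} collects estimates on the collision and transport operators. Section \ref{s3} treats the cell problems and proves Theorem \ref{T3}. Section \ref{s4} contains the linear theory, and Section \ref{s5} proves Theorems \ref{T1} and \ref{T2}. The Milne problem is recalled in the Appendix.

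{\it Notations.} The inner product and norm of $L^2_v$ are $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$. We put $|f|_\nu=|\nu^{1/2}f|_2$, where $\nu$ is the collision frequency. On the wall, $|f|_\pm^2=\int_{n\cdot v\gtrless0}f^2|n\cdot v|\dd v$. A function $r$ on $\gamma_-$ has \emph{zero flux} if $\int_{n\cdot v<0}r\sm\,|n\cdot v|\dd v=0$. Integrals of kinetic quantities are taken over the gas only. The constants in $\lesssim$ are independent of $\vep$, $\delta$ and $\Omega\in\CG$.

\section{Estimates on collision and transport operators}\label{s2}
Write $L=\nu-K$ and split $\Gamma=\Gamma_+-\Gamma_-$ into gain and loss terms.

\begin{lemma}[cf. \cite{Gr,Guo,DLYZ}]\label{coll}
We have $\nu\sim1+|v|$ and $\langle Lf,f\rangle\sim|f^\perp|_\nu^2$. The operators $K$ and $\Gamma_+(\sm,\cdot)$ are bounded on $L^2_v$, and $w\hat A$ is bounded. The kernel of $K$ satisfies $|k(v,v_*)|\lesssim|v-v_*|^{-1}e^{-c|v-v_*|^2}$, and $k_w(v,v_*)=|k(v,v_*)|w(v)/w(v_*)$ satisfies $\int k_w\dd v_*\lesssim(1+|v|)^{-1}$. Finally,
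\begin{equation}\label{Ga}
|\nu^{-1/2}\Gamma_\pm(f,g)|_2\lesssim|f|_\nu|g|_\nu,\qquad\|\nu^{-1}\Gamma_\pm(f,g)\|_\infty\lesssim\|f\|_\infty\|g\|_\infty .
\end{equation}
\end{lemma}

In the pore variables $s=t/\delta^2$, $y=x/\delta$, the function $f=(F-\rho_\infty\mu)/\sm$ solves
\begin{equation}\label{lin}
\pa_sf+\vep v\cdot\nabla_yf+\varrho Lf=\Gamma(h,u_f)+\vep\,\Xi\cdot v\sm,\qquad f|_{\gamma_-}=P_\gamma f,
\end{equation}
with $\varrho=\rho_\infty+a_f$, $h=u_f$ and $\Xi=0$. We regard \eqref{lin} as a linear equation in which $h(s,y,v)$, $\Xi(s,y)$ and a measurable $\varrho(s,y)\in[\rho_-/2,2\rho_+]$ are given. Subtracting a constant multiple of $\sm$ from a solution gives another solution.

\begin{lemma}\label{solv}
Let $\Xi=0$ and let $\|h\|_\infty$ be small. If $\|f(0)\|_\infty<\infty$, then \eqref{lin} has a unique mild solution with $\|f\|_\infty<\infty$ on bounded time intervals.
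\end{lemma}
\pf Let $t_b(y,v)$ be the first time $t>0$ at which $y-\vep tv$ leaves $\Omega$. The interior ball condition gives $t_b\ge d_0(n\cdot v)/|v|^2$ on $\gamma_+$. So for each $\nu_0>0$ there is $\theta_0$, independent of $\vep$ and $\Omega$, with
\begin{equation}\label{th0}
\sqrt{2\pi}\int_{n\cdot v>0}e^{-\nu_0t_b(y,v)}\mu\,(n\cdot v)\dd v\le\theta_0<1,\qquad y\in\pa\Omega .
\end{equation}
Replace $f$ by $e^{-\Lambda s}f$, and invert $\pa_s+\vep v\cdot\nabla+\varrho\nu+\Lambda$ along characteristics. By \eqref{th0}, the equation for the outgoing mass flux is solved by a Neumann series in $L^\infty$. The sources $\varrho Kf$ and $\Gamma(h,u_f)$ then contribute at most $C(\Lambda^{-1}+\|h\|_\infty)\|f\|_\infty$. This is a contraction for large $\Lambda$.\qed

\medskip
Let $\Omega_*=\{d\ge2d_0\}$. The map $y\mapsto y+(2d_0-d)_+N$ retracts $\Omega$ onto $\Omega_*$ and has bounded gradient. So (G3) also holds for $\Omega_*$, with a larger constant. Every ball of radius $2$ contains a ball of radius $d_0$ that lies in $\Omega_*$. Fix $0\le\beta\in C_c^\infty(B_4)$ with $\beta=1$ on $B_2$, and define on all of $\R^3$ the local average
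\[
\bar g(y)=\int_{\Omega_*}\beta(y-y')g(y')\dd y'\Big/\int_{\Omega_*}\beta(y-y')\dd y' .
\]

\begin{lemma}\label{Poi}
There is $\ell>5$, depending only on $d_0$ and $M$, with the following property. Given $f(\tau,y,v)$, put $G=\pa_\tau f+v\cdot\nabla f$ and
\[
Z^2=\int_{-\ell}^0\Big\{\int_{B_\ell}\big(|f^\perp|_2^2+|\nu^{-1/2}G|_2^2\big)\dd y+\int_{\pa\Omega\cap B_\ell}|(I-P_\gamma)f|_+^2\dd S\Big\}\dd\tau .
\]
Then there is $c_0\in\R$ such that, for all $\sigma\in(0,1]$,
\begin{align}
\int_{-5}^0\int_{B_5}|f-c_0\sm|_2^2&\lesssim Z^2,\label{P1}\\
\int_{-5}^0\int_{B_5}e^{-d/\sigma}|f-c_0\sm|_2^2&\lesssim\sigma Z^2+\int_{-5}^0\int_{B_5}|f^\perp|_2^2 .\label{P2}
\end{align}
If $f$ is independent of $\tau$, then also $|\bar a-c_0|+|\nabla\bar a|\lesssim Z$ on $B_1$.
\end{lemma}
\pf {\it Step 1. The interior.} Let $J=(-7,0)$ and let $B\subset\Omega\cap B_\ell$ be a ball of radius $d_0$. Write $Pf=(a'+b\cdot v+c'|v|^2)\sm$. Taking moments of $(\pa_\tau+v\cdot\nabla)Pf=G-(\pa_\tau+v\cdot\nabla)f^\perp$, we see that
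\begin{equation}\label{mac}
\pa_\tau a',\qquad\pa_\tau b+\nabla a',\qquad\pa_ib_j+\pa_jb_i+2\delta_{ij}\pa_\tau c',\qquad\nabla c'
\end{equation}
are $O(Z)$ in $H^{-1}(J\times B)$.

Every third derivative of $(a',b,c')$ in $(\tau,y)$ is a linear combination of second derivatives of \eqref{mac}. To check this, compute modulo \eqref{mac}. The derivatives $\pa_j\pa_kb_i$ are combinations of spatial derivatives of the symmetric gradient, so they vanish. Next, $\pa_\tau^2b\equiv-\nabla\pa_\tau a'\equiv0$. This covers all third derivatives of $b$. The remaining cases are $\pa_i\pa_j\pa_ka'\equiv-\pa_\tau\pa_j\pa_kb_i$ and $\pa_\tau^3c'\equiv-\pa_\tau^2\pa_1b_1$.

By Ne\v cas' inequality \cite{Ne}, $(a',b,c')$ is within $CZ$ of a quadratic polynomial in $L^2(J\times B)$. These polynomials form a finite dimensional space, so we may choose one for which \eqref{mac} vanishes. Thus $\|f-f_B\|_{L^2(J\times B\times\R^3)}\lesssim Z$, where $f_B=Pf_B$ has polynomial coefficients and $(\pa_\tau+v\cdot\nabla)f_B=0$. If the centers of $B$ and $B'$ are at distance at most $d_0$, the coefficients of $f_B-f_{B'}$ are $O(Z)$. Chains of balls centered in $\Omega_*$ therefore give a single such function $f_0$ for which $g=f-f_0$ is $O(Z)$ in $L^2(J\times(\Omega_*\cap B_7)\times\R^3)$. The length of the chains determines $\ell$.

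{\it Step 2. Near the wall.} For $0\le d(y)<2d_0$, let $V_y=\{v:|v+3d_0N(y)|<d_0\}$. If $v\in V_y$ and $0<t\le1$, then $d(y-tv)\ge d(y)+2d_0t$, and
\begin{equation}\label{ch}
g(\tau,y,v)=g(\tau-t,y-tv,v)+\int_0^tG(\tau-t',y-t'v,v)\dd t' .
\end{equation}
Since $\ker L$ is finite dimensional,
\begin{equation}\label{fd}
|g|_2^2\lesssim\int_{V_y}g^2\dd v+|f^\perp|_2^2 .
\end{equation}
Taking $t=1$ in \eqref{ch}, we find that $g$ is $O(Z)$ in $L^2((-6,0)\times(\Omega\cap B_6)\times\R^3)$.

Now restrict $y$ to a surface $\{d=d_1\}$ with $0\le d_1<2d_0$. For fixed $v$, the map $(y,t)\mapsto y-tv$ is injective on the set where $v\in V_y$, and its Jacobian is at least $2d_0$. Averaging the square of \eqref{ch} in $t$ gives the trace estimate
\begin{equation}\label{tr}
\int_{-5}^0\int_{\{d=d_1\}\cap B_5}\int_{V_y}g^2\lesssim\int_{-6}^0\int_{B_6}\big(|g|_2^2+|\nu^{-1/2}G|_2^2\big).
\end{equation}
The right side is $O(Z^2)$. With \eqref{fd} and the coarea formula, this proves \eqref{P1} and \eqref{P2} with $f_0$ in place of $c_0\sm$.

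{\it Step 3. The function $f_0$.} On the wall the velocities in $V_y$ are outgoing. By \eqref{tr}, $f_0-P_\gamma f$ is $O(Z)$ in $L^2$ on this part of $\gamma_+$. Since $P_\gamma f$ is a multiple of $\sm$, the components $b,c'$ of $f_0$ are $O(Z)$ in $L^2((-5,0)\times(\pa\Omega\cap B_5))$. By (G1) and (G2), $\pa\Omega\cap B_5$ contains a uniformly Lipschitz graph over a disc of fixed radius. The polynomial $c'$ depends only on $\tau$, so it is $O(Z)$. For each $\tau$ the field $b+y\,\pa_\tau c'$ is a rigid motion, and a rigid motion is controlled by its values on such a graph. Hence $b=O(Z)$, and \eqref{mac} shows that $a'$ is constant up to $O(Z)$. This proves \eqref{P1} and \eqref{P2}. The last assertion follows from \eqref{P1}, because the local average reproduces constants.\qed

\section{Approximate solutions}\label{s3}
In this section $\Omega$ is a random medium and $|\xi|,|\xi'|\le1$. We use the following standard facts \cite[Chapter 7]{JKO}. The divergence theorem holds for stationary fields, with $\M$ and $\M_\pa$ in place of the integrals. A field $\Phi\in L^2_{\rm pot}$ is orthogonal to all stationary divergence free fields in $L^2$. Almost surely $\Phi=\nabla\psi$, where $\psi$ is sublinear: $\delta\psi(\cdot/\delta)\to0$ in $L^2_{\rm loc}$, modulo constants.

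\subsection{Steady cell problems}
\begin{lemma}\label{Sto}
Problem \eqref{St} has a solution, linear in $\xi$, for which
\[
m(y):=1+\sum_{\xi\in\{e_1,e_2,e_3\}}\Big(\|W\|_{C^4(\Omega\cap B_2(y))}+\|q\|_{C^1(\Omega\cap B_2(y))}+\|\Phi_0\|_{C^0(B_2(y))}\Big)
\]
satisfies $\E\sup_{B_1}m^2<\infty$. The matrices $\KK_0$ and $\KK_1$ are symmetric and positive definite.
\end{lemma}
\pf Solvability is classical \cite{BK}, and we recall an argument. By (G1) and (G2), Poincar\'e's inequality holds for stationary fields that vanish on the solid. For $\lambda>0$, the Lax--Milgram lemma gives such a field with
\[
-\iota\Delta W_\lambda+\nabla q_\lambda=\xi,\qquad\lambda q_\lambda=-\dv W_\lambda,\qquad\M[|\nabla W_\lambda|^2+\lambda q_\lambda^2]\lesssim1 .
\]
Apply Ne\v cas' inequality on chains of balls and boundary patches. It bounds $q_\lambda-\bar q_\lambda$ and all derivatives of $\bar q_\lambda$ in mean square. Weak limits of $W_\lambda$, $q_\lambda-\bar q_\lambda$ and $-\nabla\bar q_\lambda$ solve \eqref{St}. Local regularity for the Stokes system gives the bound on $m$.

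We have $\xi'\cdot\KK_0\xi=\iota\M[\nabla W_\xi:\nabla W_{\xi'}]$. If $W_\xi=0$ and $\Phi_0=\nabla\psi$, then $\xi\cdot y+\psi-q$ is constant in $\Omega$. Sublinearity forces $\xi=0$, so $\KK_0>0$. If $S_\xi=0$, then $\operatorname{curl}W_\xi$ is stationary, harmonic, and zero on the wall, so it vanishes. Then $\M[|\nabla W_\xi|^2]=\M[|\operatorname{curl}W_\xi|^2]=0$. Hence $\KK_1>0$.\qed

\medskip
Call a stationary function $f$ \emph{admissible} if $|f|_\nu$, $|\nu^{-1/2}v\cdot\nabla f|_2$ and the traces $|f|_\pm$ are square integrable in the mean. Suppose that $f|_{\gamma_-}=P_\gamma f+r$, where $r$ has zero flux. Then
\begin{equation}\label{en0}
\M[\langle T_\ka f,f\rangle]=D(f)-\frac{\M_\pa[|r|_-^2]}{2\ka},\qquad D(f):=\frac{\M[\langle Lf,f\rangle]}{\ka^2}+\frac{\M_\pa[|(I-P_\gamma)f|_+^2]}{2\ka}.
\end{equation}

\begin{lemma}\label{cel}
For each $\ka>0$, problem \eqref{cell} has an admissible solution. The matrix $\KK(\ka)$ is well defined, symmetric, positive definite, and locally Lipschitz in $\ka$.

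Let $(\chi',\Phi')$ solve \eqref{cell} with datum $\xi'$, and put $\chi^*(y,v)=-\chi'(y,-v)$. Let $f$ be admissible, with $T_\ka f=H+\Phi\cdot v\sm$, $\Phi\in L^2_{\rm pot}$ and $f|_{\gamma_-}=P_\gamma f+r$. Then
\begin{equation}\label{rec}
\M[b_f\cdot(\xi'+\Phi')]=\M[\langle H,\chi^*\rangle]+\frac1\ka\M_\pa\Big[\int_{n\cdot v<0}r\chi^*|n\cdot v|\dd v\Big].
\end{equation}
\end{lemma}
\pf The constants in this proof may depend on $\ka$, locally uniformly. After a change of time scale, Lemma \ref{solv} solves $\pa_sg+T_\ka g=0$ with diffusive reflection and $g(0)=\xi\cdot v\sm$. The solution is stationary by uniqueness. By \eqref{en0}, $\M[|g|_2^2]$ is bounded and $D(g)$ is integrable in time. The trace estimate \eqref{tr}, which holds for any function, then controls $P_\gamma g$. So $\chi_\lambda=\int_0^\infty e^{-\lambda s}g\dd s$ is admissible for $0<\lambda\le1$, and $\lambda\chi_\lambda+T_\ka\chi_\lambda=\xi\cdot v\sm$. Identity \eqref{en0} and Lemma \ref{Poi} give
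\begin{gather*}
\lambda\M[|\chi_\lambda|_2^2]+D(\chi_\lambda)\lesssim\M[|b_\lambda|^2]^{1/2},\\
\M[|\chi_\lambda-\bar a_\lambda\sm|_\nu^2]+\E|\nabla\bar a_\lambda|^2\lesssim1+\lambda^2\M[|\chi_\lambda|_2^2]+D(\chi_\lambda).
\end{gather*}
Hence all these quantities are bounded, and $\lambda\chi_\lambda\to0$. Weak limits of $\chi_\lambda-\bar a_\lambda\sm$ and $-\ka^{-1}\nabla\bar a_\lambda$ solve \eqref{cell}. The traces are again bounded by \eqref{tr}.

The function $\chi^*$ is a multiple of $\sm$ on $\gamma_+$, and
\begin{equation}\label{adj}
-\ka^{-1}v\cdot\nabla\chi^*+\ka^{-2}L\chi^*=(\xi'+\Phi')\cdot v\sm .
\end{equation}
The field $b_{\chi^*}=b_{\chi'}$, extended by zero, is divergence free, and so it is orthogonal to $\Phi$. Green's formula now gives \eqref{rec}.

Taking $f=\chi$ gives $\xi'\cdot\M[b_\chi]=\xi\cdot\M[b_{\chi'}]$ for any choice of solutions. So $\KK$ is well defined and symmetric. By \eqref{en0}, $\xi\cdot\KK\xi=D(\chi)$. If this vanishes and $\Phi=\nabla\psi$, Lemma \ref{Poi} shows that $\chi-\ka(\xi\cdot y+\psi)\sm$ is a constant multiple of $\sm$. Sublinearity again forces $\xi=0$. Finally,
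\[
T_{\ka'}\chi=\frac\ka{\ka'}(\xi+\Phi)\cdot v\sm+\frac1{\ka'}\Big(\frac1{\ka'}-\frac1\ka\Big)L\chi,
\]
so \eqref{rec} at $\ka'$ gives the Lipschitz bound.\qed

\subsection{Knudsen layers}
For the rest of this section $\ka$ is small, and constants do not depend on it. Let $B(z,v;N,S)$ be the layer of Lemma \ref{Kr}, for a wall with inner normal $N$ and shear $S$. On a curved wall we must differentiate $B$ in $N$, and this derivative is singular at grazing velocities. We therefore smooth the layer:
\[
\FB(z,v;N,S)=\int_0^{\ka^{1/6}}\!\!\int_{\mathbb S^2}B(z+z',v;N',S)\,\beta_1(z')\,\beta_2(|N-N'|^2)\dd N'\dd z' .
\]
Here $\beta_1$ and $\beta_2$ are standard mollifiers of mass one, supported in $0<z'<\ka^{1/6}$ and in $|N-N'|<\ka^{1/3}$ respectively. The function $\FB$ is linear in $S\in\R^3$.

\begin{lemma}\label{lay}
We have $|\FB|+\ka^{1/3}|\nabla_N\FB|\lesssim|S|e^{-\sigma_0z}/w$. If $S\perp N$, then:
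\begin{itemize}
\item[(a)] $\FB$ is odd under the reflection of $v$ in the plane $S^\perp$;
\item[(b)] $E_1:=(v\cdot N)\pa_z\FB+L\FB$ satisfies $PE_1=0$ and $|E_1|_2\lesssim\ka^{1/6}|S|e^{-\sigma_0z}$;
\item[(c)] $\displaystyle\int_{v\cdot N>0}\big|\FB(0)-\hat A:N\otimes S+\zeta S\cdot v\sm\big|^2(v\cdot N)\dd v\lesssim\ka^{2/7}|S|^2$.
\end{itemize}
\end{lemma}
\pf The first bound and (a) follow from the decay and the orthogonal invariance of $B$.

The function $E_1$ is the average of $v\cdot(N-N')\pa_zB$. Moving $\pa_z$ onto $\beta_1$ gives the factor $\ka^{1/3-1/6}$. Also $PE_1=\pa_zP((v\cdot N)\FB)$. The mass and energy components vanish by (a). The momentum component vanishes because all second moments of $B$ do.

For (c), suppose first that $v\cdot N\ge2\ka^{1/3}|v|$. Then $v\cdot N'\ge\frac12v\cdot N$, and the equation for $B$ gives $|\pa_zB|\lesssim|S|\nu/(w\,v\cdot N)$. The incoming data for $N$ and $N'$ differ by $O(\ka^{1/3}|S|/w)$. For the other velocities we use the bound $|S|/w$. In both cases the expression inside the absolute value is at most
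\[
\frac{C|S|}w\min\Big\{1,\frac{\ka^{1/6}\nu}{v\cdot N}\Big\}\le\frac{C|S|}w\Big(\frac{\ka^{1/6}\nu}{v\cdot N}\Big)^{6/7}.
\]
Squaring and integrating proves (c).\qed

\subsection{Error terms}
We first estimate the approximation without slip.

\begin{lemma}\label{err}
Problem \eqref{cell} has a solution $\chi=X[W,q]+e$, $\Phi=\Phi_0+\Phi_e$, with
\[
D(e)+\M[|e|_2^2]+\ka^2\,\E\sup_{B_1}|\Phi_e|^2\lesssim\ka,\qquad\M[\exp(-\sigma_0d/\ka)|e|_2^2]\lesssim\ka^2 .
\]
\end{lemma}
\pf Start from any solution. By \eqref{CE}, $T_\ka e=-E[W]+\Phi_e\cdot v\sm$. The boundary defect of $e$ has zero flux and is $O(\ka m)$. The field $b_e$ is divergence free, and $E[W]$ is microscopic. So \eqref{en0} gives $D(e)\lesssim\ka$. In particular $\M[|e^\perp|_\nu^2]\lesssim\ka^3$.

Write $\Phi_e=\nabla\psi$ and $f=e-\ka\psi\sm$. Then $v\cdot\nabla f=-\ka^{-1}Le-\ka E[W]$, so Lemma \ref{Poi} applies to $f$ with $\E Z^2\lesssim\ka$. Replace $e$ by $f-\bar a_f\sm$ and $\Phi_e$ by $-\ka^{-1}\nabla\bar a_f$. This adds $g\sm$ to $e$ and $\ka^{-1}\nabla g$ to $\Phi_e$, where $g=\ka(\bar\psi-\psi)-\bar a_e$ is stationary. So we still have a solution of \eqref{cell}, and $D(e)$ is unchanged. The other bounds follow from Lemma \ref{Poi} with $\sigma=\ka/\sigma_0$.\qed

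\medskip
\noindent{\bf Proof of Theorem \ref{T3}:} Extend $S=S_\xi$ as a constant along the normals. Let $\Upsilon=\Upsilon(d)$ be a smooth cutoff that equals $1$ near the wall and vanishes for $d\ge d_0$. The field
\[
U=\zeta\operatorname{curl}(\Upsilon d\,S\times N)
\]
is stationary and divergence free, and equals $\zeta S$ on the wall. Define
\[
f=X[W+\ka U,q]+\ka\Upsilon\,\FB(d/\ka,v;N,S).
\]
By \eqref{CE},
\[
T_\ka f=(\xi+\Phi_0-\ka\iota\Delta U)\cdot v\sm+E[W+\ka U]+\ka^{-1}\Upsilon E_1+E_2 .
\]
Here $E_2$ collects the derivatives that fall on $\Upsilon$, $N$ and $S$, so $|E_2|_2\lesssim\ka^{-1/3}me^{-\sigma_0d/\ka}$. On the wall,
\[
f=\ka\big(q\sm+\zeta S\cdot v\sm-\hat A:N\otimes S+\FB(0)\big)-\ka^2\hat A:\nabla U .
\]
By Lemma \ref{lay}(a) and (c), the defect $r=f|_{\gamma_-}-P_\gamma f$ has zero flux and $|r|_-\lesssim\ka^{8/7}m$.

We apply \eqref{rec}, with $\chi'$ as in Lemma \ref{err}. Writing $W'=W_{\xi'}$, we have
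\[
\chi^*=W'\cdot v\sm+\ka(\hat A:\nabla W'-q'\sm)+e^* .
\]
We use $\M[m^2e^{-\sigma_0d/\ka}]\lesssim\ka$ and $|W'|\lesssim md$. The term $E[W+\ka U]$ is microscopic and odd in $v$, while $\hat A$ is even. So it pairs only with $e^{*\perp}$ and contributes $O(\ka^{3/2})$. Since $E_1$ is microscopic,
\[
\ka^{-1}\big|\M[\langle\Upsilon E_1,\chi^*\rangle]\big|\lesssim\ka^{-5/6}(\ka^2+\ka^{1/2}\ka^{3/2})\lesssim\ka^{7/6}.
\]
The layer estimate of Lemma \ref{err} gives
\[
\big|\M[\langle E_2,\chi^*\rangle]\big|\lesssim\ka^{-1/3}(\ka^2+\ka^{1/2}\ka)\lesssim\ka^{7/6}.
\]
Because $r$ has zero flux and $\M_\pa[|(I-P_\gamma)\chi'|_+^2]\lesssim\ka^2$, the boundary term is $O(\ka^{8/7})$. Hence the right side of \eqref{rec} equals
\[
\xi\cdot\KK(\ka)\xi'-\ka\iota\M[\Delta U\cdot W']+O(\ka^{8/7}).
\]

On the left side, $W+\ka U$ is orthogonal to $\Phi'$. The layer contributes $O(\ka^{3/2})$, since $\E\sup_{B_1}|\Phi'|^2\lesssim\ka^{-1}$. Therefore
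\[
\xi\cdot\KK(\ka)\xi'=\xi'\cdot\KK_0\xi+\ka\,\M[U\cdot\xi'+\iota\Delta U\cdot W']+O(\ka^{8/7}).
\]
By \eqref{St}, $\M[U\cdot\xi']=-\iota\M[U\cdot\Delta W']$. Green's formula turns the coefficient of $\ka$ into $\iota\M_\pa[U\cdot\pa_NW']$, which is \eqref{K1}. Together with Lemma \ref{Sto}, this proves the theorem.\qed

\section{Linear problem}\label{s4}
We return to an arbitrary $\Omega\in\CG$ and to equation \eqref{lin}. Put $\eta=\|h\|_\infty/\vep$. For $z=(s,y)$ let $Q_R(z)=(s-R^2,s]\times B_R(y)$. The dissipation is the measure
\[
\fm=|f^\perp|_\nu^2\dd y\dd s+\vep|(I-P_\gamma)f|_+^2\dd S\dd s .
\]
The aim of this section is the following result.

\begin{proposition}\label{prop}
There are $\alpha,\delta_0,C$, with the dependence stated in Theorem \ref{T1}, such that the following holds under \eqref{reg}. Let $\|h\|_\infty\le\delta^{\alpha/4}$, and let $f$ solve \eqref{lin} for $s>0$ with $\Xi=0$ and $f(0)=p_0(\delta y)\sm$. Then
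\begin{equation}\label{L2}
\sup_s\int_\Omega|f|_2^2\dd y+\int\dd\fm+\vep^2\int_0^\infty\!\!\int_\Omega|u|_\nu^2\le C\delta^{-3}
\end{equation}
and $\|u\|_\infty\le C\delta^{\alpha/2}$. The function $\rho^\delta(t,x)=\rho_\infty+a(t/\delta^2,x/\delta)$ takes values in $[\rho_-/2,2\rho_+]$ and satisfies \eqref{m2} and \eqref{m3}.
\end{proposition}

\subsection{$L^2$-estimate}
Let $f$ be a solution of \eqref{lin} with $\|f\|_\infty<\infty$, extended by zero to the solid. In the sense of distributions across the wall, $\pa_sa+\vep\dv b=0$ and
\begin{equation}\label{en}
\tfrac12\pa_s|f|_2^2+\vep\dv\big(ab+\tfrac12\langle vu,u\rangle\big)+\mathfrak d=\langle\Gamma(h,u),f^\perp\rangle+\vep\,\Xi\cdot b .
\end{equation}
Here $\mathfrak d=\varrho\langle Lf,f\rangle\dd y\dd s+\frac\vep2|(I-P_\gamma)f|_+^2\dd S\dd s$ is comparable to $\fm$.

A \emph{cell} is a set $\mathcal C=(s-5/\vep,s)\times B_5(y)$, and its enlargement is $\mathcal C'=(s-\ell/\vep,s)\times B_\ell(y)$. Lemma \ref{Poi}, applied in the time variable $\tau=\vep s$, and \eqref{Ga} give
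\begin{equation}\label{cp}
\vep^2\int_{\mathcal C}|u|_\nu^2\lesssim\vep^2\inf_c\int_{\mathcal C}|f-c\sm|_\nu^2\lesssim\fm(\mathcal C')+\vep^2\int_{\mathcal C'}\big(\eta^2|u|_\nu^2+|\Xi|^2\big).
\end{equation}

\begin{lemma}\label{Cac}
If $\eta$ is small and $\vep^2R$ is large, then
\[
\fm(Q_{R/2})+\vep^2\int_{Q_{R/2}}|u|_\nu^2\lesssim Y:=\int_{Q_R}\big(R^{-2}|f|_\nu^2+|\Xi|^2\big).
\]
\end{lemma}
\pf Let $0\le\varphi\le1$ vanish near the parabolic boundary of $Q_R$, with $|\nabla\varphi|^2+|\pa_s\varphi|\lesssim R^{-2}$. Put $Y_\varphi=\vep^2\int\varphi^2|u|_\nu^2$. The flux in \eqref{en} is bounded by $C\vep|f|_\nu|u|_\nu$. Testing with $\varphi^2$ gives
\begin{equation}\label{c1}
\int\varphi^2\dd\fm\lesssim Y+(YY_\varphi)^{1/2}+\eta^2Y_\varphi .
\end{equation}
Since $Y_\varphi\lesssim R^2Y$, a first choice of $\varphi$ gives the crude bound $\fm(Q_{3R/4})\lesssim R^2Y$.

Next take $\varphi=1$ on $Q_{R/2}$ and $\varphi=0$ outside $Q_{2R/3}$. On each cell, $\sup_{\mathcal C}\varphi^2\le2\inf_{\mathcal C'}\varphi^2+CR^{-2}$. Sum \eqref{cp} over a covering of $Q_{2R/3}$ with bounded overlap, and use the crude bound for the terms that carry $R^{-2}$. We get
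\[
Y_\varphi\lesssim\int\varphi^2\dd\fm+\eta^2Y_\varphi+Y .
\]
For small $\eta$, this and \eqref{c1} prove the lemma.\qed

\subsection{H\"older estimate on the density}
Consider a sequence of solutions $f_n$ on $Q_{R_n}$. All the data, including $\Omega_n\in\CG$ and $\vep_n$, may depend on $n$. We view them as functions of $(t,x)=(s/R_n^2,y/R_n)$. Let $1_n$ be the indicator of $\Omega_n/R_n$, and put $j_n=\vep_nR_nb_n$.

\begin{lemma}\label{comp}
Suppose that
\[
\eta_n\to0,\qquad\vep_n^2R_n\to\infty,\qquad R_n\sup|\Xi_n|\to0,\qquad R_n^{-5}\int_{Q_{R_n}}|f_n|_\nu^2\le C .
\]
Along a subsequence, $1_n\rightharpoonup\theta(x)$ weakly-$*$, while $|f_n-1_np\sm|_\nu\to0$ and $j_n\rightharpoonup j$ in $L^2(Q_{1/3})$. The limits satisfy $p\in L^2_tH^1_x$, $c_1\le\theta\le1$, and
\begin{equation}\label{DG}
\theta\pa_tp+\dv j=0,\qquad-j\cdot\nabla p\ge c_1\big(|j|^2+|\nabla p|^2\big),
\end{equation}
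where $c_1>0$ depends only on $d_0,M,\rho_\pm$. The images of the measures $R_n^{-3}\mathfrak d_n$ converge to $-j\cdot\nabla p\dd x\dd t$ in the interior of $Q_{1/3}$.
\end{lemma}
\pf Lemma \ref{Cac} bounds $R_n^{-3}\fm_n(Q_{R_n/2})$, and it bounds $\vep_nR_n|u_n|_\nu$ in $L^2(Q_{1/2})$. The lower bound on $\theta$ follows from (G1) and (G2).

{\it Step 1. An averaged pressure.} We work in the pore variables and omit $n$. Let $\Pi=\frac13\langle f,|v|^2\sm\rangle$. In $\Omega$ the momentum balance reads
\[
\nabla\Pi=\Xi-\vep^{-1}\pa_sb-\dv\langle f^\perp,v\otimes v\sm\rangle .
\]
Let $\Pi_1$ be a smooth average of $\Pi$ over the preceding time interval of length $\vep^{-2}$. On each ball $B\subset\Omega$ of radius $d_0$,
\[
\|\nabla\Pi_1(s)\|_{H^{-1}(B)}^2\lesssim\vep^2\int_{s-\vep^{-2}}^s\int_B\big(|\Xi|^2+\vep^2|b|^2+|f^\perp|_2^2\big).
\]
Put $p_n=\bar\Pi_1$. By Ne\v cas' inequality and chains of balls, $|\nabla_yp_n(s,y)|^2$ obeys the same bound with $B$ replaced by $\Omega\cap B_C(y)$.

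After rescaling, these averaging regions shrink to points. So $p_n$ is bounded in $L^2_tH^1_x(Q_{2/5})$. Using also \eqref{cp} and $\eta_n\to0$, we obtain
\begin{equation}\label{lsc}
\int\varphi\,\big(|j_n|^2+|\nabla_xp_n|^2\big)\dd x\dd t\le CR_n^{-3}\int\varphi\dd\mathfrak d_n+o(1)
\end{equation}
for every continuous $\varphi\ge0$ with compact support in the interior of $Q_{2/5}$.

A time interval of length $2\vep^{-2}$ is covered by $O(1/\vep)$ overlapping cells. Chaining \eqref{cp} through them costs a further factor $\vep^{-2}$ in the squared norm. Hence
\begin{equation}\label{close}
\big\||f_n-1_np_n\sm|_\nu\big\|_{L^2(Q_{2/5})}\lesssim(\vep_n^2R_n)^{-1}\to0 .
\end{equation}

{\it Step 2. Strong convergence.} Let $p_n\rightharpoonup p$ and $j_n\rightharpoonup j$. Time averages of $p_n$ converge strongly, and $1_n$ does not depend on time. So \eqref{close} gives $a_n\rightharpoonup\theta p$. Since $\pa_ta_n+\dv j_n=0$, we get the equation in \eqref{DG}. By the Aubin--Lions lemma, $a_n$ converges strongly in $L^2_tH^{-1}_{x,\rm loc}$. Therefore, for a spatial cutoff $\varphi$,
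\[
\int\varphi\,1_n(p_n-p)^2=\int\varphi\,(a_np_n-2a_np+1_np^2)+o(1)\to0 .
\]

{\it Step 3. The energy.} We pass to the limit in the rescaled identity \eqref{en}. We have $|f_n|_2^2\rightharpoonup\theta p^2$ and $a_nj_n\rightharpoonup pj$. The term $\vep_nR_n\langle vu_n,u_n\rangle$ and the right side tend to zero in $L^1$. So the limit $\mathfrak d_\infty$ of the dissipation measures satisfies
\[
\tfrac12\theta\pa_tp^2+\dv(pj)=-\mathfrak d_\infty .
\]
On the other hand, mollify $\theta\pa_tp+\dv j=0$ in time and multiply it by the mollified $p$. Since $\theta$ is independent of time, the left side above equals $j\cdot\nabla p$. Thus $\mathfrak d_\infty=-j\cdot\nabla p$. Weak lower semicontinuity in \eqref{lsc} gives the inequality in \eqref{DG}.\qed

\medskip
By \eqref{DG}, $j=-\mathcal A\nabla p$ for a measurable, symmetric, uniformly elliptic matrix $\mathcal A$. Where $\nabla p\neq0$ we may take
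\[
\mathcal A=\frac{j\otimes j}{|j\cdot\nabla p|}+I-\frac{\nabla p\otimes\nabla p}{|\nabla p|^2}.
\]
The De Giorgi--Nash--Moser theorem holds for $\theta(x)\pa_tp=\dv(\mathcal A(t,x)\nabla p)$ when $\theta$ is measurable and bounded above and below \cite{PE,St}. It gives $\alpha\in(0,\frac12)$ and $C_1$, depending only on $c_1$, such that
\begin{equation}\label{Nash}
\operatorname*{osc}_{Q_r}p\le C_1r^{2\alpha}\|p\|_{L^2(Q_{1/3})},\qquad0<r\le\tfrac14 .
\end{equation}
This fixes $\alpha$. Define
\[
\mathcal E(R)=\inf_c\Big(R^{-5}\int_{Q_R}|f-c\sm|_\nu^2\Big)^{1/2}.
\]

\begin{lemma}\label{Hol}
There are $\eta_0,R_0>0$, depending only on $d_0,M,\rho_\pm$, such that if $\eta\le\eta_0$, then
\[
\mathcal E(r)\lesssim(r/R)^\alpha\Big(\mathcal E(R)+R\sup_{Q_R}|\Xi|\Big)\qquad\text{for }R_0\vep^{-2}\le r\le R .
\]
\end{lemma}
\pf Fix $\vartheta\in(0,\frac14)$ so small that $C_1(|B_1|/c_1)^{1/2}\vartheta^{\alpha}<1$. We claim that there is $n$ such that
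\[
\mathcal E(\vartheta R)\le\vartheta^\alpha\max\Big\{\mathcal E(R),\ nR\sup_{Q_R}|\Xi|\Big\}\quad\text{whenever }\eta\le1/n,\ \vep^2R\ge n .
\]
Otherwise there is a counterexample for every $n$. Subtract the optimal constant and divide by the maximum. The resulting sequence satisfies the hypotheses of Lemma \ref{comp}, with $\mathcal E(\vartheta R_n)>\vartheta^\alpha$ and $\int_{Q_{1/3}}\theta p^2|\sm|_\nu^2\le1$. Since $\nu\ge1$, we have $\|p\|_{L^2(Q_{1/3})}^2\le1/c_1$. Strong convergence and \eqref{Nash} then give $\limsup\mathcal E(\vartheta R_n)<\vartheta^\alpha$, a contradiction. Iterating the claim over the radii $\vartheta^kR$ proves the lemma.\qed

\subsection{Weighted $L^\infty$ estimate}
\begin{lemma}\label{Linf}
Let $g$ solve \eqref{lin} for $s\le T$, with $\|g\|_\infty<\infty$ and $\|h\|_\infty$ small. Put $\varpi(s,y)=e^{-\sigma(|s-s_0|+|y-y_0|)}$, where $\sigma>0$ is a small constant. Then
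\[
\|\varpi g\|_\infty\lesssim\vep^{-3/2}J+\sup|\Xi|,\qquad J:=\sup_z\varpi(z)\Big(\int_{Q_1(z)}|g|_2^2\Big)^{1/2}.
\]
\end{lemma}
\pf Let $H=\varpi w|g|$, extended by zero to the solid, and let
\[
H_\gamma(s,y)=\sqrt{2\pi}\int_{n\cdot v>0}w^{-1}H\sm\,(n\cdot v)\dd v .
\]
Along a characteristic, $\varpi$ changes in time $t$ by a factor of at most $e^{\sigma(1+|v|)t}$. Half of the damping $\varrho\nu$ absorbs this. So for some $\nu_0>0$, Duhamel's formula and \eqref{Ga} give
\begin{equation}\label{Du}
H\le w\sm\,e^{-\nu_0t_b}\sup H_\gamma+C\CT H+CH_0,
\end{equation}
where $H_0=\|h\|_\infty\sup H+\sup|\Xi|$ and
\[
\CT H(s,y,v)=\int_0^\infty e^{-\nu_0t}\int_{\R^3}k_w(v,v_*)H(s-t,y-\vep tv,v_*)\dd v_*\dd t .
\]

Let $\mathsf k(v)$ denote either $|v|\sm$ or $k_w(v',v)$, with $v'$ arbitrary. We claim that for every $\Lambda\ge1$,
\begin{equation}\label{key}
\int_{\R^3}\mathsf k(v)\,\CT H(s,y,v)\dd v\le C\Lambda^{-1}\sup H+C_\Lambda\vep^{-3/2}J .
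\end{equation}
By Lemma \ref{coll}, the functions $\mathsf k$ and $k_w(v,\cdot)$ are within $1/\Lambda$ in $L^1$ of functions that are bounded by $C_\Lambda$ and supported in a ball of radius $C_\Lambda$. The differences, and the times $t\notin[1/\Lambda,\Lambda]$, give the first term. In what remains we use the Cauchy--Schwarz inequality and the substitution $v\mapsto y-\vep tv$, whose Jacobian is at least $(\vep/\Lambda)^3$. This gives the second term.

Now integrate \eqref{Du} over outgoing velocities. By \eqref{th0} and \eqref{key},
\[
(1-\theta_0)\sup H_\gamma\lesssim\Lambda^{-1}\sup H+C_\Lambda\vep^{-3/2}J+H_0 .
\]
Inserting \eqref{Du} into itself gives $H\lesssim\sup H_\gamma+H_0+\CT\CT H$, and \eqref{key} bounds $\CT\CT H$. We conclude by taking $\Lambda$ large.\qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop}:} By \eqref{reg}, $\vep\ge\delta^{\alpha/16}$. Hence $\eta\le\delta^{3\alpha/16}\to0$ and $\vep^2/\delta\to\infty$ as $\delta\to0$. Extend $f$ to $s<0$ by its initial value. The extension solves \eqref{lin} with $\Xi=\delta(\nabla p_0)(\delta y)1_{s<0}$, and both $u$ and $\fm$ vanish for $s<0$.

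{\it Step 1. Energy.} Test \eqref{en} with $e^{-\sigma|y|}$, use Gronwall's inequality, and let $\sigma\to0$. This shows that the left side of \eqref{L2} is finite on bounded time intervals. Summing \eqref{cp} over $(0,s)\times\Omega$ gives
\[
\vep^2\int_0^s\!\!\int_\Omega|u|_\nu^2\lesssim\fm((0,s)\times\R^3)+\delta^{-1}\|\nabla p_0\|_{L^2}^2 .
\]
Inserting this into the integral of \eqref{en}, we obtain \eqref{L2}.

{\it Step 2. Pointwise bounds.} Let $r_*=R_0\vep^{-2}$, and let $c_r(z)$ be the average of $a$ over the gas in $Q_r(z)$. By \eqref{L2}, the mean square of $|f|_\nu$ on any cylinder of radius $R\ge1/\delta$ is $O((\delta R)^{-3})$. Lemma \ref{Hol} with $R=1/\delta$ gives $\mathcal E(r)\lesssim(\delta r)^\alpha$ for $r_*\le r\le1/\delta$, at every center. Summing over dyadic radii, we find $|c_{r_*}|\lesssim1$ and
\begin{equation}\label{Cam}
|c_{r_*}(s,y)-c_{r_*}(s',y')|\lesssim\delta^\alpha\big(r_*+|s-s'|^{1/2}+|y-y'|\big)^\alpha .
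\end{equation}
If $s\ge\delta^{-2}$, we can start instead from the cylinder of radius $\sqrt s$, on which $\Xi=0$. This gives $|c_{r_*}(s,y)|\lesssim(\delta^2s)^{-3/4}$.

Apply Lemma \ref{Linf} to $g=f-c_{r_*}(z_0)\sm$, where $z_0=(s_0,y_0)$. By \eqref{Cam} and the bound on $\mathcal E(r_*)$, we have $J\lesssim r_*^{5/2}(\delta r_*)^\alpha$. So on $Q_1(z_0)$,
\[
w\,|f-c_{r_*}(z_0)\sm|\lesssim\vep^{-8}\delta^\alpha\le\delta^{\alpha/2}.
\]
This proves the bound on $u$, as well as \eqref{m2} and \eqref{m3}.

{\it Step 3. The range of $\rho^\delta$.} Suppose that no $\delta_0$ works. Then there are solutions with $\delta_n\to0$ and points $(t_n,x_n)$ at which $\rho^{\delta_n}\notin[\rho_-/2,2\rho_+]$. Since $\rho_\infty\in[\rho_-,\rho_+]$, estimates \eqref{m2} and \eqref{m3} allow us to assume that $t_n\to t_*\in(0,\infty)$. Translate $x_n$ to the origin. By \eqref{m2}, a subsequence of $\rho^{\delta_n}$ converges locally uniformly on the gas to a bounded continuous function $\rho$. We have $\rho_-\le\rho(0,\cdot)\le\rho_+$.

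Apply Lemma \ref{comp} on cylinders contained in $\{t>0\}$. It shows that $p=\rho-\rho_\infty$ satisfies \eqref{DG} on $(0,\infty)\times\R^3$. Test with $e^{-|x|}(\rho-\rho_+)_+$ and with $e^{-|x|}(\rho_--\rho)_+$. Gronwall's inequality gives $\rho_-\le\rho\le\rho_+$, which is false at $(t_*,0)$. This contradiction completes the proof.\qed

\section{Justification of the limit}\label{s5}
\noindent{\bf Proof of Theorem \ref{T1}:} Let $f^0=p_0(\delta y)\sm$. Let $f^{n+1}$ solve \eqref{lin} with initial value $f^0$ and
\[
\varrho=\rho_\infty+a^n,\qquad h=u^n,\qquad\Xi=0 .
\]
For small $\delta_0$ we have $C\delta^{\alpha/2}\le\delta^{\alpha/4}$, so Proposition \ref{prop} applies at every step. The difference $g^n=f^{n+1}-f^n$, $n\ge1$, has zero initial value and solves
\[
\big(\pa_s+\vep v\cdot\nabla+(\rho_\infty+a^n)L\big)g^n=\Gamma(u^n,u^{n+1}-u^{n-1})-(a^n-a^{n-1})Lu^n .
\]
Multiply by $e^{-s}g^n$ and use \eqref{Ga}. With $[g]^2=\int_0^\infty e^{-s}\int_\Omega|g|_\nu^2$, we get
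\[
[g^n]\lesssim\delta^{\alpha/4}\big([g^n]+[g^{n-1}]\big).
\]
So $f^n$ converges. The limit gives a solution $F$ of \eqref{B}--\eqref{BC} that satisfies \eqref{m1}--\eqref{m3} and \eqref{L2}. The same estimate proves uniqueness.

It remains to show that $F\ge0$. Let $g$ be the negative part of $F/\sm$, so that $0\le g\le|u|$. By \eqref{m1}, the collision frequency of $F$ is at least $\rho_-\nu/4$. Therefore
\[
\big(\pa_s+\vep v\cdot\nabla+\tfrac14\rho_-\nu\big)g\le2\Gamma_+(2\rho_+\sm+|u|,g),\qquad g|_{\gamma_-}\le P_\gamma g .
\]
Multiply by $g$ and integrate. The boundary term has the good sign, and the term with $|u|$ is absorbed by \eqref{Ga}. Since $\Gamma_+(\sm,\cdot)$ is bounded on $L^2_v$ and $g(0)=0$, Gronwall's inequality gives $g=0$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}:} {\it Step 1. Compactness.} Put $j^\delta=\vep b/\delta$, which is bounded in $L^2_{t,x}$ by \eqref{L2}. Along a subsequence, $j^\delta\rightharpoonup j$, and $\rho^\delta\to\rho$ locally uniformly on the gas. The ergodic theorem gives $\theta=\phi$. By Lemma \ref{comp}, $p=\rho-\rho_\infty$ satisfies \eqref{DG}. In particular $\nabla\rho\in L^2$, and $\rho_-\le\rho\le\rho_+$ as before. Also $p\in L^\infty_tL^2_x$. It remains to identify $j$.

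{\it Step 2. Test functions.} Fix a coordinate vector $\xi$ and a rational number $\hat\rho>0$, and put $\ka=\vep/\hat\rho$. In case (i), let $\Psi(y,v)=-\chi(y,-v)$, where $(\chi,\Phi)$ solves \eqref{cell}. In case (ii), let $\Psi(y,v)=-X[W,q](y,-v)$ and $\Phi=\Phi_0$. By \eqref{adj} and \eqref{CE},
\[
(-\vep v\cdot\nabla+\hat\rho L)\Psi=\vep\ka\big((\xi+\Phi)\cdot v\sm+E^*\big),\qquad\hat\rho\,\M[b_\Psi]=A(\hat\rho)\xi .
\]
Here $E^*=0$ in case (i). In case (ii), $E^*$ is microscopic and $|E^*|_2\lesssim m$.

In both cases $b_\Psi$ and $\Phi$ are independent of $\delta$. The quantity $|\Psi|_\nu+\ka^{-1}|\Psi^\perp|_\nu$ is dominated by a square integrable stationary field that is also independent of $\delta$. We need the ergodic theorem, for volume and surface averages, and the sublinearity of potentials only for these countably many fields. Fix a realization for which they hold.

Let $0\le\varphi\in C_c^\infty((0,\infty)\times\R^3)$. Test the equation for $f$ with $(\ka\delta)^{-1}\varphi\Psi$ and the measure $\dd x\dd t=\delta^5\dd y\dd s$. We obtain
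\begin{multline}\label{id}
\int\varphi\,j^\delta\cdot(\xi+\Phi)=\hat\rho\int\nabla\varphi\cdot\langle vf,\Psi\rangle\\-\int\varphi\,(\rho^\delta-\hat\rho)\langle\delta^{-1}Lf,\ka^{-1}\Psi^\perp\rangle+o(1).
\end{multline}
Four terms are hidden in $o(1)$. To bound them, note that by \eqref{L2} both $\delta^{-1}|f^\perp|_\nu$ and $\vep\delta^{-1}|u|_\nu$ are bounded in $L^2_{t,x}$.
\begin{itemize}
\item The time derivative contributes $O(\delta/\vep)$.
\item The term $\Gamma(u,u)$ pairs with $\Psi^\perp$ and contributes $O(\|u\|_\infty/\vep)$.
\item The term $E^*$ occurs only in case (ii), and it contributes $O(\vep)$.
\item Since $n\cdot b_\Psi=0$, the wall term is the pairing of $\hat\rho\delta^{-1}(I-P_\gamma)f$ with $\varphi\Psi$ on $\gamma_+$. In case (i) it vanishes, because $\Psi$ is a multiple of $\sm$ there. In case (ii) we have $|\Psi|_+\lesssim\vep m$, so it is $O(\vep^{1/2})$ by \eqref{L2}.
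\end{itemize}

{\it Step 3. Darcy's law.} Write $\Phi(x/\delta)=\nabla\psi^\delta$, with $\psi^\delta\to0$ in $L^2_{\rm loc}$. Conservation of mass gives
\[
\int\varphi\,j^\delta\cdot\Phi=-\int\psi^\delta\big(a\,\pa_t\varphi+j^\delta\cdot\nabla\varphi\big)\to0 .
\]
Also $\langle vf,\Psi\rangle=a\,b_\Psi+\langle vu,\Psi\rangle\rightharpoonup p\,\M[b_\Psi]$. For the last integral in \eqref{id} we use the convergence of the dissipation in Lemma \ref{comp}. The result is
\[
\Big|\int\varphi\,\big(j+A(\hat\rho)\nabla\rho\big)\cdot\xi\Big|\le C\sup_{\operatorname{supp}\varphi}|\rho-\hat\rho|\int\varphi\,\big(1+|j\cdot\nabla\rho|\big),
\]
with $C$ locally uniform in $\hat\rho$. Concentrate $\varphi$ at a Lebesgue point $(t,x)$, and then let $\hat\rho\to\rho(t,x)$. This gives $j=-A(\rho)\nabla\rho$ almost everywhere. So $\rho$ solves \eqref{lim}.

{\it Step 4. Uniqueness.} By Lemmas \ref{Sto} and \ref{cel}, $A$ is Lipschitz and uniformly elliptic on $[\rho_-,\rho_+]$. We use a classical truncation. Let $\rho_1,\rho_2$ be two solutions, and put $g=\rho_1-\rho_2$. Let $G_\sigma$ be the even function with $G_\sigma(0)=0$ and $G_\sigma''=\sigma^{-1}1_{(-\sigma,\sigma)}$. Testing with $G_\sigma'(g)$ gives
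\[
\phi\int G_\sigma(g(t))\dd x\le\frac C\sigma\int_{\{|g|<\sigma\}}g^2|\nabla\rho_2|^2\le C\sigma .
\]
Letting $\sigma\to0$ shows that $g=0$. Hence the whole family converges. The convergence is uniform in time by \eqref{m3}, and \eqref{m1} transfers it from $\rho^\delta$ to $F$.\qed

\section{Appendix}
We use the following result on the Milne problem \cite{BCN}, in the form stated in \cite[Appendix]{DLYZ}. If $wg$ is bounded, then the problem
\[
v_1\pa_zf+Lf=0\ \ (z>0),\qquad f(0)|_{v_1>0}=g,\qquad\langle f,v_1\sm\rangle=0
\]
has a unique solution that converges to an element $f_\infty\in\ker L$ as $z\to\infty$. It satisfies $w|f-f_\infty|\lesssim e^{-\sigma_0z}\|g\|_\infty$ for some $\sigma_0>0$. The case of shear data is the classical Kramers problem.

\begin{lemma}\label{Kr}
There is $\zeta>0$ with the following property. For $N\in\mathbb S^2$ and $S\in\R^3$, put $S_N=S-(S\cdot N)N$. Then the problem
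\[
(v\cdot N)\pa_zB+LB=0,\qquad B(0)|_{v\cdot N>0}=\hat A:N\otimes S_N-\zeta S_N\cdot v\sm
\]
has a solution $B(z,v;N,S)$ with $w|B|\lesssim|S|e^{-\sigma_0z}$. It is linear in $S$, and it is invariant under simultaneous orthogonal transformations of $v,N,S$. Moreover $\langle B,v\otimes v\sm\rangle=0$.
\end{lemma}
\pf Solve the Milne problem with datum $\hat A:N\otimes S_N$, and put $B=f-f_\infty$. Linearity and invariance follow from uniqueness, so we may take $N=e_1$ and $S=e_2$. Then $f$ is odd in $v_2$ and even in $v_3$. Hence $f_\infty=\zeta v_2\sm$ for some $\zeta$, and the only second moment of $B$ that could be nonzero is $\langle B,v_1v_2\sm\rangle$. This moment is independent of $z$ and decays, so it vanishes. It follows that $\langle v_1B,\hat A_{12}\rangle$ is independent of $z$, and so it vanishes too.

The function $g_0=\zeta v_2\sm-\hat A_{12}+B(0)$ is zero for $v_1>0$. It is not identically zero, since $\langle g_0,v_1v_2\sm\rangle=-\iota$. Therefore
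\[
0>\langle v_1g_0,g_0\rangle=-2\iota\zeta+\langle v_1B(0),B(0)\rangle=-2\iota\zeta+2\int_0^\infty\langle LB,B\rangle\dd z,
\]
which gives $\zeta>0$.\qed

\end{document}
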